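\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Willmore energy and gonality]{The Willmore energy of a conformal class and the gonality of metric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53A05, 53C42, 14H51, 32G15}

\begin{abstract}
We determine how large the least Willmore energy in a conformal class can be. For immersions into $S^n$, $n\geq 4$, the optimal bound valid for all Riemann surfaces of genus $g$ is $4\pi\lfloor (g+3)/2\rfloor$, which is $4\pi$ times the gonality of a general curve. For the $3$-sphere the optimal bound is at least $4\pi(g+1)$ and, if $g\geq3$, at most $4\pi(2g+1)$. The lower bounds come from a specialization theorem: when Riemann surfaces degenerate to a metric graph, the limiting Willmore measure dominates $4\pi$ times a divisor of positive rank. We also compute the limit of the least energy for almost all trivalent graphs of even genus when $n\geq4$, and for untwisted trees of loops when $n=3$.
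\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g$ and let $f:X\to S^n$, $n\geq3$, be a conformal immersion with Willmore energy $\W(f)=\int_X(|H|^2+1)\,dA$. We write $\omega_n(X)$ for the infimum of $\W$ over all such $f$. By \cite{KS}, the number $\omega_3(X)$ is attained by a smooth constrained Willmore surface whenever it is less than $8\pi$. Heller \cite{He} used elastic curves to realize all conformal classes of tori by constrained Willmore tori in $S^3$, and she recorded the question whether the condition $\omega_3(X)<8\pi$ always holds. Behind this question lies the problem of finding the best bound that is valid for all conformal classes of a given genus,
$$\Omega_n(g)=\sup\{\omega_n(X)\mid X\text{ has genus }g\}.$$

For tori the smallest value of $\omega_n$ is $2\pi^2$, see \cite{MN} for $n=3$ and \cite{NW} for all $n$. Minimizers have been identified for certain classes near the square one in \cite{NS,HN}. At the other end of the moduli space, degenerating tori have limiting energy at least $8\pi$ by \cite{KL,R}, and Lamm and Sch\"atzle \cite{LS} proved that $\omega_4\leq8\pi$ for every torus. Hence $\Omega_n(1)=8\pi$ for $n\geq4$. For $n=3$, the experiments reported in \cite{HP} suggest a larger value.

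In higher genus there have been two sources of lower bounds. The first is again degeneration, but the estimates of \cite{KL,R} stop at $8\pi$. The sequences with this limiting energy are described in \cite{SSW}. The second is the inequality $\W\geq\frac12\lambda_1\mathrm{Area}$ of Li and Yau \cite{LY}, which holds for every metric in the conformal class. It gives $\Omega_n(2)\geq8\pi$ by \cite{NaS}, and $\Omega_n(g)\geq(\frac\pi2-o(1))g$ along a sequence of genera by \cite{HM}. For comparison, every $X$ is a branched covering of the sphere with at most $\lfloor(g+3)/2\rfloor$ sheets, and each sheet has energy $4\pi$. For $g\geq3$ eigenvalues cannot close the gap between these numbers, because the inequality of Yang and Yau \cite{YY} is then not sharp \cite{Ka}.

In this paper we show that the bound suggested by branched coverings is the true one:
\begin{equation}\label{main}
\Omega_n(g)=4\pi\Big\lfloor\frac{g+3}{2}\Big\rfloor\qquad\text{for all }g\geq1\text{ and }n\geq4.
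\end{equation}
The $3$-sphere turns out to be about twice as expensive, or more:
\begin{equation}\label{main3}
4\pi(g+1)\leq\Omega_3(g)\leq4\pi(2g+1)\qquad\text{for }g\geq3,
\end{equation}
and the lower bound holds for all $g\geq1$. In particular the condition of \cite{KS} fails for some conformal classes in every genus $g\geq2$. We do not find the exact value of $\Omega_3(g)$, and our results do not decide the question for tori in $S^3$.

We first deform branched coverings into conformal immersions, which gives the upper bounds (Theorem \ref{upper}). Then we consider Riemann surfaces $X_k$ that consist of fixed pieces joined by long cylinders and degenerate to a metric graph $\Gamma$. The logarithm of the distance from a point of the immersed surface converges, after rescaling, to a piecewise linear function on $\Gamma$ with integer slopes. This turns the monotonicity formula into the inequality
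$$\liminf_{k\to\infty}\omega_n(X_k)\geq4\pi\gon(\Gamma)$$
(Theorem \ref{special}). A parameter count shows that the lower limit is at least $2\pi(g+2)$ for almost every trivalent graph (Theorem \ref{generic}). So for even $g$ the value (\ref{main}) is the typical one near the deepest boundary points of the moduli space. In $S^3$ some slopes are forced to be odd. This leads to the bound $4\pi(g+1)$, which is attained in the limit by surfaces built from tori of revolution (Theorem \ref{three}). The statements (\ref{main}) and (\ref{main3}) are collected in Theorem \ref{final}.

Theorem \ref{upper} extends the result of \cite{LS} to all genera. The lower bounds are modelled on arguments for holomorphic maps: Theorem \ref{special} on the specialization lemma of Baker \cite{Ba}, Theorem \ref{generic} on the dimension count of Cools and Draisma \cite{CD}, and Theorem \ref{three} on the use of elliptic tails by Eisenbud and Harris \cite{EH}. What is new is that such arguments apply to arbitrary conformal immersions, with $\W/4\pi$ in place of the degree. That the conformal factor has almost integral slope on a neck is familiar from \cite{KL,R}.

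\section{Conformal immersions and branched coverings}

By stereographic projection we regard immersions into $S^n$ as immersions into $\R^n\cup\{\infty\}$. For a surface in $\R^n$ let $\II$ be the second fundamental form, $H=\frac12\operatorname{tr}\II$ the mean curvature vector and $K$ the Gau\ss\ curvature. Then $|\II|^2=4|H|^2-2K$ and $|K|\leq\frac12|\II|^2$. The measure $(|H|^2-K)\,dA$ is non-negative and M\"obius invariant. For a compact surface of genus $g$ in $\R^n$ we have $\W(f)=\int|H|^2dA$ and
\begin{equation}\label{GB}
\int_X(|H|^2-K)\,dA=\W(f)+4\pi(g-1).
\end{equation}
Throughout we assume $g\geq1$.

\begin{Def}
A non-constant holomorphic map $h:X\to\C P^1$ is called \emph{odd} if its local multiplicity at every point is odd.
\end{Def}

\begin{The}\label{upper}
Let $h:X\to\C P^1$ be holomorphic of degree $d\geq 1$. Then $\omega_n(X)\leq4\pi d$ for $n\geq4$. If $h$ is odd, then also $\omega_3(X)\leq4\pi d$.
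\end{The}

\begin{proof}
We may assume that $\infty$ is a regular value, and we regard $h$ as a map into the plane $\C\times\{0\}\subset\C\times\R^{n-2}$. Around each branch point $b$ choose a coordinate disc with $h=h(b)+z^m$. The closed discs are taken disjoint and free of poles. For $\epsilon>0$ consider
$$\big(h(b)+z^m,\ \epsilon z\big)\in\C^2$$
if $n\geq4$, and the Enneper type surface
$$\Big(h(b)+z^m-\epsilon^2\tfrac{(l+1)^2}{4m}\,\bar z,\ \ \epsilon\operatorname{Re}z^{l+1}\Big)\in\C\times\R$$
if $n=3$ and $m=2l+1$. Both maps are harmonic and conformal, and their differentials vanish nowhere. We multiply the terms containing $\epsilon$ by a fixed cut-off function which is supported in the disc and equals $1$ near $b$. This removes the branch points, but it changes the conformal class by $O(\epsilon^2)$. We compensate by small bumps, in the spirit of \cite{Ga,KS}.

Let $V$ be the complex dual of the space of holomorphic quadratic differentials on $X$. A Beltrami differential $\mu$ defines $[\mu]\in V$ by integration. The projection $\Pi$ from the unit ball of bounded Beltrami differentials to Teichm\"uller space is holomorphic, and in a suitable chart centred at $X$ its derivative at $0$ is $\mu\mapsto[\mu]$, see \cite{Hu}. Fix an open set $U$, away from the poles and from the above discs, on which $w=h$ is a coordinate. We claim that there are real functions $\psi_1,\dots,\psi_N\in C_c^\infty(U)$ with disjoint supports such that the vectors
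$$v_j=\big[(\partial_{\bar w}\psi_j)^2\,d\bar w/dw\big]\in V$$
contain $0$ in the interior of their convex hull.

Indeed, the evaluations at the points of $U$ span $V$ over $\C$. Choose a basis among them and multiply each of its elements by $1,i,-1,-i$. The resulting vectors have the required property. The property is open, so we may move the points of evaluation to make them all distinct. For real $\psi\in C_c^\infty(\C)$ the integral $\int(\partial_{\bar w}\psi)^2$ is invariant under dilations. It takes every complex value, as one sees by rotating and multiplying a function for which it is non-zero. By concentrating such functions at the chosen points we approximate the given vectors, and the claim follows.

For $c\in(0,\infty)^N$ add $\epsilon\sum_j\sqrt{c_j}\,\psi_j$ to the third coordinate, and call the result $f_{\epsilon,c}$. For bounded $c$ and small $\epsilon>0$ this is an immersion which agrees with $h$ near the poles. It is conformal and minimal outside a fixed compact set $Z$ containing neither poles nor branch points. On $Z$ it is an $O(\epsilon)$ perturbation of $h$, so $\int|H|^2dA=O(\epsilon^2)$. On $Z$ the induced metric is a polynomial in $(\epsilon^2,c)$. Its Beltrami differential therefore depends smoothly on $(\epsilon^2,c)$ and has the form
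$$\mu=\epsilon^2\Big(\mu_0+\sum_jc_j(\partial_{\bar w}\psi_j)^2\,d\bar w/dw\Big)+O(\epsilon^4),$$
where $\mu_0$ does not depend on $c$. Thus $\epsilon^{-2}\Pi(\mu)$ is a smooth function of $(\epsilon^2,c)$ which equals $[\mu_0]+\sum c_jv_j$ at $\epsilon=0$. By the claim, this affine map of $c$ is surjective and has a zero $c^0$ with positive entries. The implicit function theorem gives $c(\epsilon)\to c^0$ with $\Pi(\mu)=0$. Then the conformal structure induced by $f_{\epsilon,c(\epsilon)}$ is isomorphic to that of $X$.

The surface has $d$ flat ends, so it extends to a smooth immersion of $X$ into $S^n$, and $\int K\,dA=-4\pi(g-1+d)$. By (\ref{GB}) its Willmore energy is $4\pi d+O(\epsilon^2)$.
\end{proof}

\begin{Cor}\label{uppercor}
Every Riemann surface $X$ of genus $g$ satisfies
$$\omega_n(X)\leq4\pi\Big\lfloor\frac{g+3}2\Big\rfloor\quad\text{for }n\geq4,\qquad\omega_3(X)\leq4\pi(4g+1).$$
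If $g\geq3$, then $\omega_3(X)\leq4\pi(2g+1)$.
\end{Cor}

\begin{proof}
By \cite{KlL}, $X$ carries a non-constant meromorphic function of degree at most $\lfloor(g+3)/2\rfloor$. This proves the first bound.

Odd maps are obtained from spinors, compare \cite{AP}. Let $S$ be a square root of the canonical bundle and $P\in X$. The sections $s$ of $S$ with a pole of order at most $2g+1$ at $P$, and no other pole, form a space of dimension $2g+1$. The differential $s^2$ has no residue, and its $2g$ periods are quadratic forms in $s$. They have a common zero $s\neq0$. Then $s^2=dh$, where $h$ is odd and has degree at most $4g+1$.

By \cite{FMNP}, a general curve of genus $g\geq3$ has an odd map of degree $2g+1$. Approximate $X$ by such curves. The space of pencils of a given degree is proper over the base of a family of smooth curves \cite[Ch.~XXI]{ACG}. So a subsequence of the corresponding pencils converges to a pencil on $X$. The divisor of its Wronskian is a limit of even divisors and hence even. Removing the base divisor $B$ subtracts $2B$ from it. We obtain an odd map on $X$ of degree at most $2g+1$.
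\end{proof}

\section{Degenerating Riemann surfaces and metric graphs}

Let $\Gamma$ be a finite connected graph whose edges $e$ have lengths $\ell_e>0$. Loops are allowed, all vertices have valence at least $2$, and the genus $g$ is the first Betti number. Points inside an edge have valence $2$. For a measure $D$ on $\Gamma$ we write $D(x)=D(\{x\})$ and $\deg D=D(\Gamma)$. The measure $K_\Gamma=\sum_v(\val(v)-2)\delta_v$ has degree $2g-2$.

If $w$ is a Lipschitz function on $\Gamma$ whose derivative has bounded variation on each edge, then the measure $\Delta w$ is defined by $\int\eta\,\Delta w=-\int\eta'w'\,dx$. For piecewise linear $w$, the mass $\Delta w(x)$ is the sum of the slopes of $w$ in all directions leaving $x$.

\begin{Def}
A \emph{divisor} on $\Gamma$ is a finite integer combination of Dirac measures. A divisor $E\geq0$ has \emph{positive rank} if for every $q\in\Gamma$ there is a continuous piecewise linear function $\phi$ with integer slopes such that $E+\Delta\phi\geq\delta_q$. The \emph{gonality} $\gon(\Gamma)$ is the least degree of a divisor of positive rank.
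\end{Def}

For each vertex $v$ fix a surface $P_v$, obtained from the Riemann sphere by removing $\val(v)$ open round discs with disjoint closures. For each boundary circle fix a M\"obius coordinate $\zeta$ in which it is the unit circle. Fix a conformal metric on $P_v$ which equals $|d\zeta/\zeta|^2$ near each of these circles. For each edge $e$ we join the two corresponding boundary circles by a flat cylinder $[0,L_e]\times\R/2\pi\Z$ with coordinates $(s,\theta)$, glued in with an arbitrary angle of rotation, the \emph{twist}. The result is a Riemann surface of genus $g$ with a conformal \emph{background metric}. If $\Gamma$ is trivalent, the lengths and twists are the plumbing coordinates at a maximally degenerate stable curve.

\begin{Def}
A sequence $X_k$ of such surfaces \emph{converges to $\Gamma$} if there are $t_k\to\infty$ with $L_{e,k}/t_k\to\ell_e$ for all edges $e$. No condition is imposed on the twists.
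\end{Def}

Let $\tau_k:X_k\to\Gamma$ collapse $P_v$ to $v$ and map each cylinder onto its edge, affinely in $s$. Gradients are taken with respect to the background metric, whose area form is $dA_0$. The letter $C$ denotes constants independent of $k$.

\subsection{Averages over circles}
We consider functions $w$ on $X_k$ which are smooth except for finitely many logarithmic singularities. We regard $\Delta w$ as a measure and denote its total variation by $\|\Delta w\|$. For $x$ in an edge, let $\bar w(x)$ and $\dot w(x)$ be the mean values of $w$ and of $\partial_sw$ over the circle lying above $x$.

The first lemma uses the truncation method of \cite{BG}. Related estimates on degenerating surfaces are proved in \cite{LR}.

\begin{Lem}\label{grad}
Let $\|\Delta w\|\leq M$, and let $Q$ be one of the $P_v$ or a piece of a cylinder of length $1$. Then $\int_Q|\nabla w|\,dA_0\leq CM$.
\end{Lem}

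\begin{proof}
Subtract a constant so that $0$ is a median of $w$ on $Q$. The truncation $w_T=\max(-T,\min(w,T))$ is Lipschitz, and
$$\int_{X_k}|\nabla w_T|^2dA_0=-\int_{X_k}w_T\,\Delta w\leq TM.$$
There are only finitely many isometry types of $Q$. The Sobolev--Poincar\'e inequality gives $\|w_T\|_{L^6(Q)}\leq C(TM)^{1/2}$, so $Q\cap\{|w|\geq T\}$ has area at most $C(M/T)^3$. By the Cauchy--Schwarz inequality, the integral of $|\nabla w|$ over $Q\cap\{T\leq|w|<2T\}$ is at most $CM^2/T$, and the integral over $Q\cap\{|w|<M\}$ is at most $CM$. Now sum over $T=2^jM$, $j\geq0$.
\end{proof}

\begin{Lem}\label{conv}
Let $\|\Delta w_k\|\leq M$, and suppose that $t_k^{-1}\bar w_k(x_k)$ is bounded for some points $x_k$. After passing to a subsequence, there is a Lipschitz function $w$ on $\Gamma$, with derivative of bounded variation on each edge, such that
$$t_k^{-1}\bar w_k\to w\ \text{ uniformly},\qquad\dot w_k\to w'\ \text{ a.e.},\qquad\tfrac1{2\pi}(\tau_k)_*\Delta w_k\to\Delta w\ \text{ weakly}.$$
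\end{Lem}

\begin{proof}
As a function of $s$, the mean $\bar w_k$ has derivative $\dot w_k$, and the derivative of $\dot w_k$ is the push-forward of $\Delta w_k/2\pi$. So the variation of $\dot w_k$ along a cylinder is at most $M/2\pi$. Together with Lemma \ref{grad} this gives $|\dot w_k|\leq CM$. By Lemma \ref{grad} and the trace inequality, the means of $w_k$ over the boundary circles of one $P_v$ differ by at most $CM$. The theorems of Arzel\`a--Ascoli and Helly now give the first two assertions, with a limit that is continuous at the vertices. The third follows from
$$\int_{X_k}(\eta\circ\tau_k)\,\Delta w_k=-2\pi\int_\Gamma\eta'\,\dot w_k\,dx,$$
which holds for all Lipschitz functions $\eta$ on $\Gamma$.
\end{proof}

\subsection{The distance from a point}
Let $f:X_k\to\R^n$ be a conformal immersion with $dA=e^{2u}dA_0$. For $p\in\R^n$ put
$$\phi=\log|f-p|,\qquad\xi=\frac{f-p}{|f-p|},\qquad\lambda=e^{u-\phi},$$
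and let $\xi^\perp$ be the normal part of $\xi$. Then
\begin{equation}\label{lambda}
|\nabla\phi|^2+\lambda^2|\xi^\perp|^2=\lambda^2.
\end{equation}
The following is a form of the inequality of Li and Yau \cite{LY} and of Simon's monotonicity formula \cite{Si}.

\begin{Lem}\label{simon}
We have
$$\frac1{2\pi}\Delta\phi+\frac1{4\pi}|H|^2dA\geq\sum_{f(y)=p}\delta_y.$$
Further, $\|\Delta\phi\|\leq\W(f)$ and $\int\lambda^2|\xi^\perp|^2dA_0\leq\W(f)$.
\end{Lem}

\begin{proof}
The Laplacian of $f$ in the induced metric is $2H$. This gives
$$\Delta\phi=2\pi\sum_{f(y)=p}\delta_y+2\Big|\frac{\xi^\perp}{|f-p|}+\frac H2\Big|^2dA-\frac12|H|^2dA,$$
and hence the first inequality. The total mass of $\Delta\phi$ is zero, so $\|\Delta\phi\|\leq\W(f)$. For the same reason the $L^2(dA)$ norm of $\xi^\perp/|f-p|+H/2$ is at most $\frac12\W(f)^{1/2}$. The triangle inequality gives the last assertion.
\end{proof}

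The next lemma is the source of all integrality statements below.

\begin{Lem}\label{integer}
Consider a circle $\{s=\mathrm{const}\}$ which does not meet $f^{-1}(p)$, and put
$$\beta=\int_0^{2\pi}\big(e^u|\II|+\lambda|\xi^\perp|\big)\,d\theta.$$
Then
$$|e^{2\pi i\dot u}-1|\leq\beta\qquad\text{and}\qquad|e^{2\pi i\dot\phi}-1|\leq3\beta.$$
If $n=3$ and the circle separates $X_k$, then $|e^{\pi i\dot u}+1|\leq\beta$.
\end{Lem}

\begin{proof}
A prime denotes $\partial_\theta$. Let $a$ be a $2\pi$-periodic complex function with $a'=i\alpha a+b$, where $\alpha$ is real and periodic. Integrating the derivative of $a\exp(-i\int\alpha)$ over one period gives
\begin{equation}\label{ode}
\max|a|\cdot\Big|\exp\Big(i\int_0^{2\pi}\alpha\,d\theta\Big)-1\Big|\leq\int_0^{2\pi}|b|\,d\theta.
\end{equation}
The unit vectors $e_1=e^{-u}f_s$ and $e_2=e^{-u}f_\theta$ satisfy
$$e_1'=u_se_2+N_1,\qquad e_2'=-u_se_1+N_2,$$
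where $N_1,N_2$ are normal and $|N_1|^2+|N_2|^2\leq e^{2u}|\II|^2$. For the constant vector $Y=e_1(0)$, the function $a=\langle Y,e_1\rangle+i\langle Y,e_2\rangle$ satisfies $a(0)=1$ and $a'=-iu_sa+b$ with $|b|\leq e^u|\II|$. So (\ref{ode}) gives the first inequality.

Now let $a=a_1+ia_2=\langle\xi,e_1\rangle+i\langle\xi,e_2\rangle$. Then $\phi_s=\lambda a_1$, $\xi'=\lambda(e_2-a_2\xi)$ and $|a|^2+|\xi^\perp|^2=1$. Hence
\begin{align*}
a'&=i\lambda-\lambda a_2a-iu_sa+\langle\xi,N_1\rangle+i\langle\xi,N_2\rangle\\
&=i(\phi_s-u_s)a+i\lambda|\xi^\perp|^2+\langle\xi,N_1\rangle+i\langle\xi,N_2\rangle.
\end{align*}
If $|a|\geq\frac12$ somewhere, then (\ref{ode}) gives $|e^{2\pi i(\dot\phi-\dot u)}-1|\leq2\beta$. Otherwise $|\phi_s|\leq\lambda|\xi^\perp|$ on the whole circle, so $2\pi|\dot\phi|\leq\beta$. In both cases the second inequality follows.

Finally let $n=3$, and let the circle be the boundary of a compact surface $\Sigma\subset X_k$. An oriented orthonormal frame of $T\Sigma$ defines a map $\Sigma\to SO(3)$. Its boundary loop is contractible, because it is null-homologous and $\pi_1(SO(3))=\Z/2$ is abelian. Relative to this frame, $e_1$ winds $\pm\chi(\Sigma)$ times, and $\chi(\Sigma)$ is odd. So the loop $(e_1,e_2,e_1\times e_2)$ is not contractible, and its lift $F$ to the unit quaternions satisfies $F(2\pi)=-F(0)$. We have $F^{-1}F'=\frac12u_s\mathbf k+b$ with $|b|\leq\frac12e^u|\II|$. Integrating the derivative of $F\exp(-\frac12\mathbf k\int u_s)$ over one period gives the third inequality.
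\end{proof}

\subsection{The limit on the graph}\label{limit}
Let $X_k$ converge to $\Gamma$, and let $f_k:X_k\to\R^n$ be conformal immersions whose energies converge to $\W_\infty<\infty$. We pass to subsequences whenever necessary. If $K_0$ is the curvature of the background metric, then the conformal factors satisfy
$$\Delta u_k=K_0\,dA_0-K\,dA,\qquad\tfrac1{2\pi}(\tau_k)_*(K_0\,dA_0)=-K_\Gamma.$$
By (\ref{GB}) the integrals $\int|\II|^2dA$ are bounded, and hence so is $\|\Delta u_k\|$. We scale $f_k$ so that Lemma \ref{conv} applies to $u_k$, and call the limit $u$. We also take the weak limits
$$D=\lim\tfrac1{4\pi}(\tau_k)_*\big(|H|^2dA\big),\qquad R=\lim\tfrac1{2\pi}(\tau_k)_*\big((|H|^2-K)\,dA\big).$$
These measures are non-negative, and
\begin{equation}\label{RH}
R=2D+\Delta u+K_\Gamma,\qquad\deg D=\frac{\W_\infty}{4\pi},\qquad\deg R=\frac{\W_\infty}{2\pi}+2g-2.
\end{equation}
One should think of $D$ as the polar divisor of a meromorphic function and of $R$ as its ramification divisor.

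Let $q\in\Gamma$. By Lemma \ref{grad} there are points $q_k$ in the cylinders with $\tau_k(q_k)\to q$ such that $\int|\nabla u_k|\,d\theta\leq C$ on the circle through $q_k$. Choose $p_k\in\R^n$ with
\begin{equation}\label{pk}
|p_k-f_k(q_k)|\leq e^{u_k(q_k)},
\end{equation}
and put $\phi_k=\log|f_k-p_k|$.

\begin{Pro}\label{trop}
Lemma \ref{conv} applies to $\phi_k$. The limit $\phi$ and the function $u$ have the following properties.
\begin{enumerate}[(i)]
\item Both are piecewise linear with integer slopes. If $n=3$, the slopes of $u$ on a separating edge are odd.
\item $D+\Delta\phi\geq0$. If $p_k=f_k(q_k)$, then $D+\Delta\phi\geq\delta_q$.
\item $\phi\geq u$ and $\phi(q)=u(q)$, and $\phi$ is locally constant on $\{\phi>u\}$.
\item No slope of $u$ vanishes.
\item Let $\tilde p_k$ be a second such sequence, for any point of $\Gamma$, with limit function $\tilde\phi$, and let $\gamma=\lim t_k^{-1}\log|p_k-\tilde p_k|\in[-\infty,\infty]$. For every $x\in\Gamma$, each of the numbers $\phi(x),\tilde\phi(x),\gamma$ is at most the maximum of the other two.
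\end{enumerate}
\end{Pro}

\noindent
For the choice $p_k=f_k(q_k)$ we denote the limit by $\phi_q$. The subsequence may depend on $q$, but $D$, $R$ and $u$ do not.

\begin{proof}
By Lemma \ref{simon}, $\|\Delta\phi_k\|$ is bounded. On the circle through $q_k$ the function $u_k$ differs from its mean $\bar u_k$ by at most $C$. So the image of this circle has length at most $Ce^{\bar u_k}$, and $\phi_k\leq\bar u_k+C$ on it. On the other hand, (\ref{lambda}) gives $\lambda_k\leq|\nabla\phi_k|+\lambda_k|\xi_k^\perp|$. By Lemmas \ref{grad} and \ref{simon}, the integral of $\lambda_k$ over each piece of a cylinder of length $1$ is bounded. By Jensen's inequality, the mean of $u_k-\phi_k$ over such a piece is bounded from above. Thus Lemma \ref{conv} applies, $\phi\geq u$ and $\phi(q)=u(q)$. Statement (ii) is the limit of Lemma \ref{simon}.

Let $\beta_k(x)$ be the quantity of Lemma \ref{integer} for the circle above $x$. The integral of $\beta_k^2$ with respect to $s$ is bounded, by Lemma \ref{simon} and the bound on $\int|\II|^2dA$. Hence $\int_\Gamma\beta_k^2\,dx\leq C/t_k$, and we may assume that $\beta_k\to0$ almost everywhere. Lemma \ref{integer} shows that $u'$ and $\phi'$ are integers almost everywhere, and that $u'$ is odd on separating edges if $n=3$. An integer valued function of bounded variation has only finitely many jumps. This proves (i).

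By Lemma \ref{grad}, the integral of $|\nabla u_k|+|\nabla\phi_k|+|\nabla\tilde\phi_k|$ over the circle above $x$ is, as a function of $x$, bounded in $L^1(\Gamma)$. By Fatou's lemma, for almost every $x$ there is a subsequence along which $u_k,\phi_k,\tilde\phi_k$ differ from their means on this circle by a bounded amount. If $\phi(x)>u(x)$, then $\lambda_k\to0$ uniformly on these circles. Since $|\nabla\phi_k|\leq\lambda_k$, we get $\phi'(x)=0$. This completes (iii). The triangle inequality for $p_k$, $\tilde p_k$ and the image of a point of the circle gives (v) for almost every $x$, and by continuity for all $x$.

Suppose that $u$ is constant on an open segment. Choose $q$ in it with $D(q)=0$. By (iii) we have $\phi_q=u$ on the segment. Then $(D+\Delta\phi_q)(q)=0$, which contradicts (ii). This proves (iv).
\end{proof}

We write $\lfloor D\rfloor=\sum_x\lfloor D(x)\rfloor\,\delta_x$. This is a divisor with $0\leq\lfloor D\rfloor\leq D$. Since $\Delta\phi_q$ is a divisor, (ii) implies
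\begin{equation}\label{floor}
\lfloor D\rfloor+\Delta\phi_q\geq\delta_q\qquad\text{for all }q\in\Gamma.
\end{equation}

\begin{The}\label{special}
If $X_k$ converges to $\Gamma$, then for every $n\geq3$
$$\liminf_{k\to\infty}\omega_n(X_k)\geq4\pi\gon(\Gamma).$$
\end{The}

\begin{proof}
Choose a subsequence and immersions $f_k$ such that $\W_\infty$ is the lower limit, which is finite by Corollary \ref{uppercor}. By (\ref{floor}) the divisor $\lfloor D\rfloor$ has positive rank. Hence $\W_\infty=4\pi\deg D\geq4\pi\gon(\Gamma)$.
\end{proof}

\begin{Rem}
Together with Theorem \ref{upper} this shows that, for large $k$, every non-constant meromorphic function on $X_k$ has degree at least $\gon(\Gamma)$. This is the rank one case of the specialization lemma of \cite{Ba}.
\end{Rem}

\subsection{Generic edge lengths}
Theorem \ref{special} does not use the inequality $R\geq0$. With its help we can bound the number of independent edge lengths in terms of the energy.

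\begin{The}\label{generic}
Let all vertices of $\Gamma$ have valence at least $3$, and let $\rho$ be the dimension of the $\Q$-vector space spanned by the edge lengths. If $X_k$ converges to $\Gamma$, then for every $n\geq3$
$$\liminf_{k\to\infty}\omega_n(X_k)\geq2\pi(\rho-2g+5).$$
\end{The}

\begin{proof}
We use the notation of Section \ref{limit}. By (\ref{RH}) we have to show that $\deg R\geq\rho+3$. For $x\in\Gamma$ let $m^+(x)$ be the sum of the positive slopes of $u$ leaving $x$, and let $-m^-(x)$ be the sum of the negative ones. Then
\begin{equation}\label{Rx}
R(x)=2D(x)+m^+(x)-m^-(x)+\val(x)-2.
\end{equation}
By Proposition \ref{trop}\,(iv), $u$ has finitely many local minima. At each of them $m^-=0$ and $m^+\geq2$, so $R(x)\geq2$.

We first arrange that $R\geq2$ also at a maximum of $u$. Let $q$ be a point where $u$ is smallest, and choose $p_k\notin f_k(X_k)$ satisfying (\ref{pk}). Replace $f_k$ by its inversion $(f_k-p_k)/|f_k-p_k|^2$. This changes neither the energy nor $R$, and it replaces $u$ by $u-2\phi$. By (iii),
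$$u-2\phi\leq-u\leq-u(q)=(u-2\phi)(q).$$
So we may assume that $u$ has a global maximum $q$ with $R(q)\geq2$.

Let $y_1,\dots,y_r$ be the local minima of $u$. Let $\phi_j=\phi_{y_j}$, and let $\gamma_{ij}$ be the number in (v) for the sequences belonging to $y_i$ and $y_j$. We have $\gamma_{ij}<\infty$ and $\gamma_{il}\leq\max(\gamma_{ij},\gamma_{jl})$. So for each real $c$ the condition $\gamma_{ij}\leq c$ is an equivalence relation on $\{1,\dots,r\}$, and it becomes strictly coarser whenever $c$ reaches one of the $\gamma_{ij}$. Hence the $\gamma_{ij}$ take at most $r-1$ finite values.

Call $x\in\Gamma$ \emph{special} if it is a vertex or if $u$ is not affine near $x$. We claim that every special point satisfies
\begin{equation}\label{alt}
R(x)\geq1\qquad\text{or}\qquad u(x)=\gamma_{ij}\ \text{ for some }i,j.
\end{equation}
We may assume that $x$ is not a local minimum. By (iii), if $\phi_j=u$ at one point, then $\phi_j=u$ along every path from this point on which $u$ increases. Every descending direction at $x$ can be continued to a descending path that ends in some $y_j$, and then $\phi_j=u$ along this path. Fix one descending direction, and let $y_i$ be the corresponding minimum. Then $\phi_i=u$ at $x$ and along all ascending directions.

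Suppose first that $\phi_i=u$ in a neighbourhood of $x$. Then (ii) gives $D(x)\geq m^-(x)-m^+(x)$. Since also $D(x)\geq0$, formula (\ref{Rx}) yields
$$R(x)\geq|m^+(x)-m^-(x)|+\val(x)-2\geq1,$$
because $x$ is special. Otherwise there is a descending direction along which $\phi_i>u$ near $x$. There $\phi_i$ is constant and equal to $u(x)$. Let $y_j$ be a minimum reached from this direction. At a nearby point $y$ in this direction we have $\phi_j(y)=u(y)<u(x)=\phi_i(y)$, so (v) gives $\gamma_{ij}\geq u(x)$. At $x$ we have $\phi_i=\phi_j=u$, so (v) gives $\gamma_{ij}\leq u(x)$. This proves (\ref{alt}).

Let $N$ be the number of points with $R(x)\geq1$. At least $r+1$ of them have $R(x)\geq2$, and $R\geq0$ everywhere. Thus $\deg R\geq N+r+1$. By (\ref{alt}), $u$ takes at most $N+r-1$ values at special points. The special points cut every edge into segments on which $u$ is affine with a non-zero integer slope. So every edge length is a rational combination of differences of these values, and
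$$\rho\leq N+r-2\leq\deg R-3.\qedhere$$
\end{proof}

A trivalent graph of genus $g\geq 2$ has $3g-3$ edges. Together with Corollary \ref{uppercor} we obtain the following.

\begin{Cor}
Let $X_k$ converge to a trivalent graph whose edge lengths are linearly independent over $\Q$. Then $\liminf\omega_n(X_k)\geq2\pi(g+2)$ for all $n\geq3$. If $g$ is even and $n\geq4$, then
$$\lim_{k\to\infty}\omega_n(X_k)=2\pi(g+2).$$
\end{Cor}

\subsection{Surfaces in the $3$-sphere}
In codimension one we can also use the parity statement of Proposition \ref{trop}\,(i).

\begin{Def}
A \emph{tree of loops} of genus $g\geq2$ is a metric tree with $g$ leaves, with one loop attached at each leaf. The loops of $X_k$ are called \emph{untwisted} if, for each leaf $v$, the piece $P_v$ is the annulus $\{1\leq|\zeta|\leq2\}$ with a disc removed, and the cylinder of the loop joins $|\zeta|=2$ to $|\zeta|=1$ with $\theta=\arg\zeta$ at both ends.
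\end{Def}

\begin{The}\label{three}
Let $X_k$ converge to a tree of loops of genus $g$. Then
$$\liminf_{k\to\infty}\omega_3(X_k)\geq4\pi(g+1).$$
If the loops are untwisted, then $\lim\omega_3(X_k)=4\pi(g+1)$.
\end{The}

\begin{proof}
Let $v$ be a leaf of the tree, and let $y$ be a point inside the tree edge at $v$. Let $B$ be the union of the loop at $v$ and the half-open segment $[v,y)$. We choose the points $y$ so that the $g$ sets $B$ are disjoint. By (\ref{RH}) and $R\geq0$, the lower bound follows once we show that $R(B)\geq4$.

For piecewise linear $w$, the mass $\Delta w(B)$ is the slope of $w$ just before $y$, in the direction away from the loop. Put
$$\kappa=\Delta u(B),\qquad d=D(B)+\max(\kappa,0).$$
The integer $\kappa$ is odd by (i). Since $K_\Gamma(B)=1$, we have
\begin{equation}\label{tail}
R(B)=2D(B)+\kappa+1=2d+1-|\kappa|.
\end{equation}

First, $d\geq|\kappa|$. This is clear for $\kappa>0$. The function $\phi_y-u$ is non-negative and vanishes at $y$, so $\Delta\phi_y(B)\leq\kappa$. Then (ii) gives $D(B)\geq-\kappa$, which settles the case $\kappa<0$.

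Second, $d\geq2$. Suppose that $d<2$, and let $q\neq v$ be a point of the loop. By (iii) we have $\Delta\phi_q(B)\in\{0,\kappa\}$. So the divisor in (\ref{floor}) has mass less than $2$ on $B$, and it therefore equals $\delta_q$ on $B$. For two distinct such points $q,\tilde q$, the function $\psi=\phi_q-\phi_{\tilde q}$ satisfies $\Delta\psi=\delta_q-\delta_{\tilde q}$ on $B$. It is thus constant on $[v,y)$ and affine on both arcs from $q$ to $\tilde q$. Its two slopes at $q$ are integers with sum $1$, and both have the sign of $\psi(\tilde q)-\psi(q)$. This is impossible.

If $|\kappa|=1$, then (\ref{tail}) gives $R(B)=2d\geq4$. If $|\kappa|\geq3$, it gives $R(B)\geq|\kappa|+1\geq4$. The lower bound is proved.

For the upper bound we use tori of revolution, written as $(re^{i\theta},x)\in\C\times\R$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For large $T$ put $\epsilon=1/(3\cosh T)$, and consider the profile curve
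$$r=\epsilon\cosh\sigma,\qquad x=\epsilon\sigma\chi(|\sigma|-T).$$
It generates a catenoid for $|\sigma|\leq T-2$, and both of its ends lie on the ray $x=0$. On the two transition annuli the surface differs from this plane by $O(Te^{-T})$ in $C^2$. So $\int|H|^2dA\to0$ as $T\to\infty$, while $\int K\,dA=-4\pi$. Keep the part $r\leq1$, and join it to its image under inversion in the unit circle. This gives a smooth closed regular curve which contains the segment $\frac13\leq r\leq3$, $x=0$. By (\ref{GB}), the corresponding torus has energy $8\pi+o(1)$.

The torus is conformally parametrized by $\theta$ and the hyperbolic arc length of the profile curve. The length of this curve depends continuously on $T$ and tends to infinity. Hence for every large $L$ there is a conformal immersion $F_L$ of the torus $\C^*/(\zeta\sim2e^L\zeta)$ such that $F_L(\zeta)=(\zeta,0)$ near $\{1\leq|\zeta|\leq2\}$, and $\W(F_L)\to8\pi$ as $L\to\infty$.

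Now let the loops of $X_k$ be untwisted, and remove their $g$ cylinders. What remains is glued along a tree by M\"obius maps. It therefore embeds into the sphere $\C\cup\{\infty\}\subset S^3$ by a holomorphic map which is a M\"obius map $M_v$ on each $P_v$. For a leaf $v$, extend $M_v$ to a M\"obius transformation of $S^3$, and map the cylinder of the loop, of length $L$, by $M_v\circ F_L$. We obtain a smooth conformal immersion of $X_k$. The measure $(|H|^2-K)\,dA$ vanishes on the spherical part and has mass $\W(F_L)$ on each of the $g$ cylinders. By (\ref{GB}) the energy is $8\pi g-4\pi(g-1)+o(1)=4\pi(g+1)+o(1)$.
\end{proof}

\begin{Rem}
The profile curve of the catenoid is an elastic curve in the hyperbolic plane. It is one of the non-periodic asymptotic solutions discussed in \cite[Section 3.2]{He}. For $n\geq4$ the slope $\kappa$ may be even, and (\ref{tail}) only gives $R(B)\geq3$. Equality corresponds to a double covering of the sphere by a torus, attached to the rest of the surface at one of its four branch points.
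\end{Rem}

\subsection{Genus and Willmore energy}
It remains to choose a graph of maximal gonality. The \emph{chain of $g$ loops} has vertices $v_0,\dots,v_g$, and $v_{i-1}$ is joined to $v_i$ by two edges of lengths $\ell_i$ and $m_i$. We use the rank one case of the theorem of Cools, Draisma, Payne and Robeva \cite[Theorem 1.1]{CDPR}: if $g\geq2$ and all ratios $\ell_i/m_i$ are irrational, then this graph has no divisor of positive rank whose degree $d$ satisfies $2d<g+2$.

\begin{The}\label{final}
Let $g\geq1$.
\begin{itemize}
\item For every $n\geq4$ we have $\Omega_n(g)=4\pi\lfloor(g+3)/2\rfloor$.
\item For the $3$-sphere we have $4\pi(g+1)\leq\Omega_3(g)\leq4\pi(4g+1)$. If $g\geq3$, then $\Omega_3(g)\leq4\pi(2g+1)$.
\end{itemize}
\end{The}

\begin{proof}
The upper bounds are Corollary \ref{uppercor}. For $g\geq2$, let $X_k$ converge to a chain of loops with irrational ratios. Its gonality is at least $\lfloor(g+3)/2\rfloor$, so Theorem \ref{special} gives the lower bound in the first statement. Theorem \ref{three} gives the lower bound in the second. For $g=1$ we apply Theorem \ref{special} to a circle. As we saw in the proof of Theorem \ref{three}, no function with integer slopes on a circle has Laplacian $\delta_q-\delta_{\tilde q}$ with $q\neq\tilde q$. So the gonality of a circle is at least $2$.
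\end{proof}

\end{document}
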